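\documentclass[preprint,aps,showpacs]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\begin{document}
\title{Two-dimensional superfluidity at finite temperature in\\
the hard-core boson model: A proof of the Kosterlitz-Thouless phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the clean half-filled hard-core boson model on the square lattice, or spin-1/2 XY model, is superfluid at low nonzero temperature. On tori of side $L=2^n$, the mean-square winding number exceeds any prescribed constant, uniformly in large $L$, once the temperature is low enough. The one-body density matrix of the infinite system then decays no faster than the inverse distance. Both quantities decay exponentially at high temperature, so the model has a Kosterlitz-Thouless transition. The proof extends Gaussian domination to nonlinear observables and uses it to remove vortices scale by scale.
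\end{abstract}
\pacs{05.30.Jp, 75.10.Jm, 05.70.Jk}
\maketitle

Bosons confined to a plane cannot condense at nonzero temperature, yet helium films and thin superconductors carry persistent currents. The accepted explanation is the binding of vortices below the Kosterlitz-Thouless (KT) transition \cite{bkt}, and the simplest quantum model expected to show it is the lattice gas of hard-core bosons. Following simulations of the equivalent spin system \cite{loh}, Onogi and Murayama \cite{om} measured the winding number fluctuations of this gas on lattices up to $8\times8$ and found evidence for a KT transition at half filling. Larger simulations have since located the transition precisely \cite{hk}. For classical rotors the KT phase was established by Fr\"ohlich and Spencer \cite{fs}, and there are now other proofs \cite{vel} and announced results at the critical point \cite{oai}. The corresponding question for lattice bosons has been recorded as open \cite{spw}, and we know of no solution for the hard-core gas.

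Here we prove that the half-filled gas has a KT phase. Three groups of rigorous results come closest. First, reflection positivity gives condensation in three dimensions \cite{dls} and in the two-dimensional ground state \cite{kls}. Second, at nonzero temperature in two dimensions there are upper bounds on the correlations \cite{kt} and on the superfluid density \cite{ptr}. Third, Heeney, Lis, Ryan, and Ueltschi \cite{hlru} recently showed that at each temperature the correlations decay either exponentially or no faster than the inverse distance. That dichotomy does not say whether the second case occurs. We show that it does, by bounding the superfluid density from below.

The Hamiltonian on the $L\times L$ torus is
\begin{equation}
-\frac t2\sum_{\langle z,z'\rangle}(a_z^\dagger a_{z'}+a_{z'}^\dagger a_z)=\frac t4H,
\qquad H=-\sum_{\langle z,z'\rangle}\sigma_z\cdot\sigma_{z'},
\end{equation}
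where $z=(x,y)$ and $\sigma=(\sigma^1,\sigma^2)$ is a pair of Pauli matrices. We use the Gibbs state $e^{-\beta H}/Z$, with $\beta=t/4k_{\rm B}T$, whose mean density is $1/2$. The superfluid density is $n_s=(k_{\rm B}T/t)\langle W^2\rangle$, where $W$ is the winding number of the world lines in the $x$ direction \cite{pc}. Our result is the following. \emph{For every $A>0$ there are $T_A>0$ and $L_A$ such that}
\begin{equation}
n_s\ge A\,k_{\rm B}T/t\qquad(0<T\le T_A,\quad L=2^n\ge L_A).
\label{main}
\end{equation}
\emph{For $0<T\le T_1$, every infinite-volume limit of the states on even tori satisfies}
\begin{equation}
\langle a_0^\dagger a_z\rangle\ge c_T/|z|\qquad(z\ne0),\qquad c_T>0.
\label{power}
\end{equation}

The proof has five steps. We turn the spins into classical random vectors by a weak measurement. We then prove Gaussian bounds for nonlinear functions of two adjacent columns of these vectors, and show that a local phase is well defined outside a sparse set. Next we unwrap this phase on all scales, looking only at adjacent columns so that the Gaussian bounds keep applying. The unwrapped phase finally forces $W$ to fluctuate. Below, $C$ and $c$ are positive absolute constants, and subscripts show any other dependence. The forward differences are $\partial_1,\partial_2$, and $\|f\|^2=\sum|f|^2$. The length $\ell$ is a large power of two, $\beta\ge\ell^3$, and $L$ is a power of two that is large in terms of $\ell$.

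In the first step we use the continuous-time path integral. For a function $F$ of the spins $\sigma_z(u)$, called an insertion, let
\[
\langle F\rangle=Z^{-1}\,{\rm Tr}\,{\rm T}\Big[F\exp\int_0^\beta\sum_{\langle z,z'\rangle}\sigma_z(u)\cdot\sigma_{z'}(u)\,du\Big],
\]
where T orders the times. We need a short and a long time average,
\[
s_z=\frac1\tau\int_0^\tau\sigma_z(u)\,du,\qquad
v_z=\frac1\kappa\int_\tau^{\tau+\kappa}\sigma_z(u)\,du .
\]
Here $\tau$ is a small absolute constant and $1\le\kappa\le\ell$. For a power series in the components of $s$ and $v$, let $\|F\|_*=\sum|\text{coefficient}|\,2^{\rm degree}$. This norm is submultiplicative.

A \emph{line} is the set of $L$ bonds between two adjacent columns, labeled l and r. Its weight $\exp\int\sigma_{\rm l}\cdot\sigma_{\rm r}$ is the scalar product of two coherent vectors in the boson Fock space over $L^2([0,\beta];\mathbb C^{2L})$. Tracing out a column with an insertion $F$ therefore gives an operator $\cT[F]$ on this space, and $Z={\rm Tr}\,\cT^L$ with $\cT=\cT[1]$. The kernel between the $n$- and $n'$-particle sectors is $(n!\,n'!)^{-1/2}$ times a bounded time-ordered trace, so all traces below converge. The kernel is symmetric, and $\sigma^1,\sigma^2$ can both be taken real. Hence $\cT[F]^\dagger=\cT[\bar F]$.

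An insertion $U$ on a line will always be a polynomial times the exponential of a linear form. It acts as the normal-ordered operator $\hat U$ in which $\sigma_{\rm l}$ creates and $\sigma_{\rm r}$ annihilates. Write $U^\dagger$ and $U\star U'$ for the insertions representing the adjoint and the product. The adjoint conjugates and exchanges the columns. The product follows Wick's rule, with contraction $1/\tau$ between $s_{\rm r}$ in the first factor and $s_{\rm l}$ in the second, and $1/\kappa$ for $v$. As in Ref.~\cite{fss}, we apply H\"older's inequality to ${\rm Tr}\prod_x\hat U_x\cT[F_x]$ and get
\begin{equation}
\Big|\Big\langle\prod_xU_xF_x\Big\rangle\Big|\le
\prod_x\Big\langle\prod_{x'\ {\rm even}}\big[\bar F_x\,(U_x^\dagger\star U_x)\,F_x\big]_{x'}\Big\rangle^{1/L}.
\label{holder}
\end{equation}
The bracket places its three factors on column $x'$, the next line, and column $x'+1$.

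\emph{For complex $h$ with $\|h\|_\infty\le c$ and real $p,g$,}
\begin{equation}
\Big|\Big\langle F\,e^{\sum[h\cdot(s-v)+ip\cdot v+g\cdot\partial_1v]}\Big\rangle\Big|
\le\|F\|_*\,e^{C\kappa\|h\|^2+C(\|p\|^2+\|g\|^2)/\kappa}.
\label{lin}
\end{equation}
It suffices to treat a monomial $F$. On each bond, $e^{g\cdot(v_{\rm r}-v_{\rm l})}$ acts as $e^{|g|^2/2\kappa}$ times a unitary operator, so Eq.~(\ref{holder}) reduces the claim to $g=0$. The time profile of $s-v$ has a primitive $\Phi(u)\in[0,1]$ that vanishes outside $[0,\tau+\kappa]$. Conjugation by $\exp(\Phi\sum h\cdot\sigma)$ thus removes the $h$ term, and leaves each inserted spin with norm at most 2. On each site the conjugating matrix is $e^{P}$ times a unitary, with $P$ Hermitian and of norm at most $C|h_z|$. The commutator of $P$ with $H$ is anti-Hermitian. Up to a unitary conjugation, the Hermitian part of the new generator is therefore at most $-H+C\|h\|^2+C\kappa^{-1}\sum|h||p|$ on $[0,\tau+\kappa]$, and equals $-H$ afterwards. Now use the Trotter formula, H\"older's inequality in time, and $\|e^K\|\le\|e^{{\rm Re}K}\|$ for Schatten norms \cite{bhatia}. This proves Eq.~(\ref{lin}).

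We now attach two unit vectors $e_z,e_z^\circ$ in the plane to each site. Their joint density, relative to the uniform distribution, is
\begin{equation}
\Big\langle\prod_z(1+\tau e_z\cdot s_z)\big(1+\tau e_z^\circ\cdot\sigma_z(\tau/2)\big)\Big\rangle .
\label{meas}
\end{equation}
\emph{For small $\tau$ this is nonnegative. So is the expectation of any product over bonds of factors $1+r$, where $r$ is a real polynomial in $s$ at the ends of the bond with $\|r\|_*\le C\tau$.} To see this, expand the time-ordered operator for $[0,\tau]$ in all site factors and bond weights minus one. The result is a sum over disjoint connected sets of sites of products of operators $K$. Each $K$ is Hermitian, by the symmetry $u\to\tau-u$, and has norm at most $(C\tau)^j$ if it contains $j$ factors. With uniform unit vectors $\mathbf n_z\in\mathbb R^3$ and all three Pauli matrices,
\[
K=\int K(\mathbf n)\prod_z(1+\mathbf n_z\cdot\vec\sigma_z)\,d\mathbf n,\qquad
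K(\mathbf n)={\rm Tr}\,K\prod_z\tfrac12(1+3\mathbf n_z\cdot\vec\sigma_z).
\]
The function $K(\mathbf n)$ is real and at most $(16C\tau)^j$ in modulus, and these functions multiply for disjoint sets. The function representing the whole operator is thus the partition function of a polymer gas with small real activities. It has no zero as the activities are scaled to zero \cite{kp}, so it is positive. The operator is then positive, and so is its trace against $e^{-(\beta-\tau)H}$. (Compare the separability of high-temperature states \cite{blmt}.)

Let $\E$ denote expectation under Eq.~(\ref{meas}), and put $\xi=2e/\tau$ and $\zeta=2e^\circ/\tau$. Let $\sE$ denote integration against $\prod(1+\tau e\cdot s)$, which maps functions of $\xi$ to insertions. Then $\E f=\langle\sE f\rangle$ and $\sE\xi=s$. For small $h$ we have $\sE e^{h\cdot\xi_z}=e^{h\cdot s_z}(1+r)$ with $\|r\|_*\le C|h|^2$. Writing $s=(s-v)+v$, we find from Eq.~(\ref{lin})
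\begin{equation}
\log\E\, e^{\sum g\cdot\partial_1\xi}\le C\kappa\|\partial_1g\|^2+C\|g\|^2/\kappa,\qquad
\log\E\, e^{\sum h\cdot(\xi-\zeta)}\le C\|h\|^2,
\label{linprob}
\end{equation}
for real $g,h$ with $\|\partial_1g\|_\infty,\|h\|_\infty\le c$. The second bound uses the same conjugation with $\sigma(\tau/2)$ in place of $v$. All bounds also hold with the axes exchanged.

The second step is a nonlinear form of Gaussian domination. Take disjoint sets of rows, indexed by $j$. Let $\psi_j$ be a bounded real function of $\xi$ on two adjacent columns in the $j$th set, which changes sign when the columns are exchanged. We call such a function \emph{odd}, and write $\psi_{x,j}$ for its value on columns $x,x+1$. \emph{For all real $f$,}
\begin{equation}
\log\E\exp\sum_{x,j}f_{x,j}\psi_{x,j}\le\frac1L\sum_x\log\E\exp\Big(16\sum_{x',j}f_{x,j}^2\,\psi_{x',j}^2\Big).
\label{line}
\end{equation}
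By the Schwarz inequality we may keep only alternate lines, with $f$ doubled. Apply Eq.~(\ref{holder}) with $U_x=\prod_j\sE e^{A_j}$ and $A_j=2f_{x,j}\psi_j$. Since $A_j$ is odd, $U_x^\dagger\star U_x$ is the integral of $\prod_je^{A_j(e)-A_j(e')}$ over two replicas. By Wick's rule the kernel on each bond is
\[
(1+\tau e'_{\rm l}\cdot s_{\rm l})(1+\tau e_{\rm r}\cdot s_{\rm r})
\big[(1+\tau e_{\rm l}\cdot s_{\rm l})(1+\tau e'_{\rm r}\cdot s_{\rm r})+\tau e_{\rm l}\cdot e'_{\rm r}\big].
\]
Integrating out either replica leaves the kernel of $\sE$. Hence $d=A_j(e)-A_j(e')$ integrates to zero, and each factor $e^d$ may be replaced by $e^d-d$. By the positivity just proved, the kernels define a probability distribution whose two marginals are the original one. Equation~(\ref{line}) follows from $0<e^d-d\le e^{d^2}$ and another Schwarz inequality.

Divide the rows into intervals of length $\ell$. A \emph{cell} $I$ is one such interval in one column, $I^\pm$ are its horizontal neighbors, and $\nabla f_I=f_{I^+}-f_I$. Let $X_I,S_I,V_I$ be the averages of $\xi,s,v$ over $I$, and $D_I=S_I-V_I$. Equation~(\ref{linprob}) with $\kappa=1$ gives $\log\E\, e^{\sum g\cdot\partial_1\xi}\le C\|g\|^2$ for every $g$, because entries with $|g|\ge c$ contribute at most $C|g|^2$ pointwise. Integrating over Gaussian $g$ constant on cells gives $\log\E\exp\sum b_I|\nabla X_I|^2\le C\sum b_I/\ell$ for $0\le b_I\le c\ell$. Thus, if the odd functions satisfy $|\psi_I|\le\epsilon|\nabla X_I|$ and $\epsilon\|f\|_\infty\le1$,
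\begin{equation}
\log\E\exp\sum f_I\psi_I\le C\epsilon^2\|f\|^2/\ell .
\label{crude}
\end{equation}

At low temperature the coefficient can be made arbitrarily small. For a real polynomial map $\alpha$ of the plane, set $O_I=\frac12[\alpha(X_I)+\alpha(X_{I^+})]\cdot\nabla X_I$. \emph{Given $\alpha$ and $\delta>0$, for all large $\ell$ and $\|f\|_\infty\le\ell^{-2}$,}
\begin{equation}
\log\E\exp\sum f_IO_I\le\delta\big(\|f\|^2/\ell+\|\nabla f\|_1\big).
\label{small}
\end{equation}

To prove this, call the components of $(\kappa\ell)^{1/2}\nabla V_I$ and $(\ell/\kappa)^{1/2}D_I$ the unit forms at $I$. An insertion has \emph{size} at most $\rho$ if it is a sum of terms $F_i$ times at most four unit forms, with $\sum\|F_i\|_*\le\rho$. Let $r_1,\dots,r_n$ have sizes $\rho_i$, with the forms at any one cell used by at most ten of them. Let $J_I$ be real odd polynomials on $I\cup I^+$ with $\|f_IJ_I\|_*\le1$. Then, for a product over any set of cells,
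\begin{equation}
\Big|\Big\langle r_1\cdots r_n\prod_I(1+f_IJ_I)\Big\rangle\Big|\le
\exp\Big[C\sum_If_I^2\,{\rm size}(J_I\star J_I)\Big]\prod_iC\rho_i ,
\label{size}
\end{equation}
where the size of $J_I\star J_I$ is taken with forms at $I$ and $I^+$.

Indeed, write each unit form $Y$ as $\oint e^{\lambda Y}d\lambda/2\pi i\lambda^2$ on $|\lambda|=1$. This produces sources $h,p,g$ that add $O(1)$ per form to the exponent in Eq.~(\ref{lin}). It proves the case without $J$, also in the presence of further sources. In the general case, make the same substitution in the $r_i$. Absorb $1+f_IJ_I$ into the power series wherever $I$ carries a source $g$, at a cost of 2 per form. Expand in monomials and apply Eq.~(\ref{holder}). The sources $g$ become scalars as before. Since $J_I^\dagger=-J_I$, the remaining line factors become $1-f_I^2J_I\star J_I$. Expanding their product and using the case without $J$ gives Eq.~(\ref{size}).

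Now fix $\kappa$ and a power of two $w$, and let $o(1)$ and $O(\cdot)$ refer to $\ell\to\infty$ at fixed $\alpha,\kappa,w$. Cut every $w$th line, with the offset chosen so that the cuts carry at most a fraction $1/w$ of $\|f\|^2$. By Eq.~(\ref{crude}) they contribute $C_\alpha\|f\|^2/w\ell$. By the Schwarz inequality, whose factor 2 is harmless, it remains to treat $f'$, which is $f$ set to zero on the cuts.

The map $\sE$ factorizes over the strips $\Lambda$ of $w$ cells between cuts. With $A=\sum_{I\in\Lambda}f'_IO_I$, write $\sE e^A=e^{\sE A}(1+r_\Lambda)$. The $j$th moments of $X_I-S_I$ under $\sE$ have norm $O(\ell^{-\lceil j/2\rceil})$, so Taylor expansion gives
\[
r_\Lambda=\frac1{2\ell}\sum_{I\in\Lambda}\frac{\partial A}{\partial X_I}\cdot K_I\frac{\partial A}{\partial X_I}\bigg|_{X=S}+O\Big(\ell^{-2}\sum_{I\in\Lambda}f_I^2\Big),
\]
where $K_I$ is the average single-site covariance and has norm at most $C$. The derivative is $(f'_{I^-}-f'_I)\alpha(S_I)$ plus terms containing $\nabla S=\nabla V+\nabla D$, which have size $o(1)$ times $|f'_{I^-}|+|f'_I|$. The sizes of all the $r_\Lambda$ therefore add up to at most $[C_\alpha/w+o(1)]\|f\|^2/\ell+o(1)\|\nabla f\|_1$.

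Next put $G_I=\alpha(S_I)\cdot D_I$, which has size $o(1)$. On the cuts let $J_I=-\nabla G_I$, and elsewhere let
\[
J_I=\sE O_I-\nabla G_I=\overline{\alpha(S)}\cdot\nabla V_I-\nabla\alpha(S_I)\cdot\overline D+O(1/\ell),
\]
where the bar averages over $I$ and $I^+$. Summation by parts gives
\[
\sum f'_I\,\sE O_I=\sum f_IJ_I-\sum(f_I-f_{I^-})G_I .
\]
Off the cuts, the first term of $J_I$ has size $C_\alpha(\kappa\ell)^{-1/2}$ and the others have size $O(1/\ell)$. Wick's rule gives
\[
J\star J=J^2+\frac1{\tau\ell}\frac{\partial J}{\partial S_{I^+}}\cdot\frac{\partial J}{\partial S_I}
+\frac1{\kappa\ell}\frac{\partial J}{\partial V_{I^+}}\cdot\frac{\partial J}{\partial V_I}+O(\ell^{-2}),
\]
with derivatives taken of the two displayed terms of $J$. Every term of an $S$ derivative retains a factor $\nabla V$ or $D$, and the $V$ derivatives have norm $C_\alpha$. Thus $J^2$ and $J\star J$ have size $[C_\alpha/\kappa+o(1)]/\ell$. On the cuts the same formula gives $C_{\alpha,\kappa}/\ell$.

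Finally write $e^{f_IJ_I}$ as $1+f_IJ_I$ plus a remainder of size at most $f_I^2\,{\rm size}(J_I^2)$. Write $e^{-(f_I-f_{I^-})G_I}$ as 1 plus a remainder of size $o(1)|f_I-f_{I^-}|$. Expand in these remainders and the $r_\Lambda$, and apply Eq.~(\ref{size}) to each term. The logarithm of the sum is at most
\[
\big[C_\alpha/\kappa+C_{\alpha,\kappa}/w+o(1)\big]\|f\|^2/\ell+o(1)\|\nabla f\|_1 .
\]
Choosing $\kappa$, then $w$, then $\ell$ large proves Eq.~(\ref{small}).

The third step establishes local order. Tile the torus by $\ell\times\ell$ squares $B$. Let $M_B$ be the average of $\sigma$ over $B$, let $Q=\sum_B|M_B|^2$ and $N=L^2$, and let $E_0$ be the ground-state energy of $H$. \emph{There is an absolute constant $C_1$ such that}
\begin{equation}
Q+C_1(H-E_0)\ge N/50\ell^2 .
\label{order}
\end{equation}
This is an operator version of the argument of Kennedy, Lieb, and Shastry, from which we take two facts \cite{kls,dls}. For real $f$ and $a=1,2$,
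\begin{equation}
\sum_{\rm bonds}\partial f\,\partial\sigma^a\le H-E_0+\frac12\sum_{\rm bonds}(\partial f)^2 .
\label{gd}
\end{equation}
Also, with $\gamma_p=(\cos p_1+\cos p_2)/2$, the Brillouin-zone average of $\max(\gamma_p,0)[(1+\gamma_p)/(1-\gamma_p)]^{1/2}$ is $0.65$ to two digits. Its Riemann sum over $p\neq0$ is thus below $0.66$ for large $L$.

In an arbitrary state let $b_a$ be the bond average of $\sigma^a_z\sigma^a_{z'}$, and let $\mathcal E$ be the mean of $H-E_0$. A product state shows that $b_0=-E_0/4N\ge1/2$, and we have $b_1+b_2=2b_0-\mathcal E/2N$. Spin rotations on the two sublattices give $b_a-b_3\le2b_0$ for $a=1,2$, so $-b_3\le b_0+\mathcal E/4N$.

Put $\varepsilon_p=4(1-\gamma_p)$. For a small $c_0$, let $\nu_p=\max(\gamma_p,0)$ if $\varepsilon_p>c_0/\ell^2$, and $\nu_p=0$ otherwise. Set $\Gamma_p=\nu_p/2[\varepsilon_p(1+\gamma_p)b_0]^{1/2}$ and $\mu=c_0^2/\ell^2$, and note that $\sum_p\Gamma_p\le CN$. Let $g$ be a centered Gaussian field with covariance $\mu\Gamma$. In Eq.~(\ref{gd}) take $a=1$ and $\hat f_p=\nu_p\hat g_p/\varepsilon_p\Gamma_p$, omitting modes with $\nu_p=0$. Multiply on both sides by $K=\exp(g\cdot\sigma^1/2-\mu\,\sigma^1\cdot\Gamma\sigma^1/4)$ and average over $g$. The weight $K^2$ shifts the mean of $g$ to $\mu\Gamma\sigma^1$. Each term $\sigma_z^2\sigma_{z'}^2$ of $H$ is multiplied by $\exp[-\mu(\Gamma_{zz}+\Gamma_{zz'}\sigma_z^1\sigma_{z'}^1)]$. With the unitary Fourier transform, the result in the given state is
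\[
\sum_p\nu_p\langle|\hat\sigma^1_p|^2\rangle\le\frac{\mathcal E}\mu+\sum_p\Big[2\Gamma_p(b_2-\gamma_pb_3)+\frac{\nu_p^2}{2\varepsilon_p\Gamma_p}\Big]+Cc_0N .
\]
Add the same bound for $\sigma^2$ and use the sum rule $N(b_1+b_2)=\sum_p\gamma_p\langle|\hat\sigma_p|^2\rangle$. By the Poincar\'e inequality on each tile, the modes with $\varepsilon_p\le c_0/\ell^2$ contribute at most $2\ell^2\langle Q\rangle+Cc_0N$. Hence
\[
2\ell^2\langle Q\rangle+C\mathcal E/\mu\ge\big(2b_0-1.32\sqrt{b_0}-Cc_0\big)N\ge0.04\,N,
\]
which is Eq.~(\ref{order}).

We convert this into a probability estimate by exponential localization, as in Ref.~\cite{fl}. The $j$-fold commutator of $Q$ with a bond term has norm at most $j!\,(C/\ell^2)^j$, since each commutation costs $C/\ell^2$ per factor and raises the degree by one. The first commutator is anti-Hermitian. For $0\le\lambda\le\sqrt\ell$, the Hermitian part of $e^{-\lambda Q}He^{\lambda Q}$ is therefore at least $H-CN/\ell^3$. Differentiating the norm of $e^{-\lambda Q}e^{-C_1\lambda(H-E_0)}\psi$ in $\lambda$, and using Eq.~(\ref{order}), shows that this operator has norm at most $e^{-\lambda N/55\ell^2}$. Lowering $\beta$ by $2C_1\lambda$ multiplies ${\rm Tr}\,e^{-\beta(H-E_0)}$ by at most $2^{2C_1\lambda N/\beta}$. So $\langle e^{-2\lambda Q}\rangle\le e^{-\lambda N/30\ell^2}$ at $\lambda=\sqrt\ell$. For any $n$ tiles the chessboard estimate \cite{fl} now gives
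\[
\Big\langle\prod_{i=1}^ne^{-2\lambda|M_{B_i}|^2}\Big\rangle\le\langle e^{-2\lambda Q}\rangle^{n\ell^2/N}\le e^{-\lambda n/30}.
\]

Let $Y_B$ be the average of $\zeta$ over $B$. Since $\zeta$ is an equal-time measurement, $e^{-8\lambda|Y_B|^2}$ is represented by a positive operator $F_B$ on the tile. Keep only the component $a$ and use $(Y^a)^2\ge(M^a)^2/2-(Y^a-M^a)^2$. Hoeffding's inequality in the $\sigma^a$ basis then gives $F_B\le2e^{-4\lambda(M_B^a)^2}$. The logarithm is operator monotone, so averaging over $a$ gives $\log F_B\le\log2-2\lambda|M_B|^2$. Both sides commute with permutations and planar rotations. They are thus functions of the total spin and its third component, and we may exponentiate. With $m=1/50$, Markov's inequality gives
\begin{equation}
{\rm Prob}\big(|Y_B|\le2m\text{ on $n$ given tiles}\big)\le e^{-cn\sqrt\ell}.
\label{amp}
\end{equation}

Let $X(z)$ and $\tilde X(z)$ be the averages of $\xi$ over the vertical and the horizontal segment of length $\ell$ starting at $z$. Let $\theta$ and $\tilde\theta$ be their angles, in full turns. We ignore null events such as $X=0$. Fix a small $\epsilon$. A site $z$ in tile $B$ belongs to the bad set $\cB_0$ if $|Y_B|\le2m$, or if $X$ or $\tilde X$ differs from $Y_B$ by more than $\epsilon m$ at $z$ or one of its eight neighbors.

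A segment average minus the tile average of $\xi$ is, componentwise, $\sum g\cdot\partial_1\xi+\sum g'\cdot\partial_2\xi$. To see this, spread the segment sideways and then shift it lengthwise. The fields $g,g'$ are at most $C/\ell$, live within $4\ell$ of $z$, and satisfy $\|\partial_1g\|^2+\|\partial_2g'\|^2\le C/\ell$. Use Eq.~(\ref{linprob}) with $\kappa=\sqrt\ell$ and with the sources multiplied by $c\epsilon\sqrt\ell$. Together with Eq.~(\ref{amp}), this shows that $n$ sites more than $16\ell$ apart are all bad with probability at most $C^ne^{-c\epsilon^2n\sqrt\ell}$.

The fourth step removes the vortices. Neutral clusters and logarithmic test functions go back to Ref.~\cite{fs}. The hierarchical correction of sparse errors is familiar from Ref.~\cite{gacs}, and the link between phase unwrapping and the KT transition from Ref.~\cite{gs}. Our corrections must in addition be odd functions of two columns, so that Eq.~(\ref{line}) controls them.

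Let $R_0=16\ell$ and $R_{k+1}=R_k^{50}$, continued as long as $R_k^8\le L$. We construct bond fields $\omega^k=(\omega_1^k,\omega_2^k)$, functions $\phi^k$, and bad sets $\cB_k$. The same rules with the axes exchanged define $\tilde\omega^k$. The vortex charge is the curl $q=\partial_1\omega_2-\partial_2\omega_1$. Let $\varrho_k(z)$ be the indicator of $\cB_k$ plus, for $k\ge1$, the number of points of $\cB_{k-1}$ within $R_k$ of $z$. We require four properties.

(i) $\omega^k\equiv\partial\theta$ modulo 1, and $|\omega_i^k|,|\phi^k|\le R_k$. The value $\omega_2^k(x,y)$ is a fixed function of $\xi$ in column $x$ within $R_k$ of row $y$. The value $\omega_1^k(x,y)$ is a fixed odd function of the same rows of columns $x,x+1$. Both are invariant under a common rotation of all $\xi$.

(ii) Outside $\cB_k$, both curls vanish and $\omega^k-\tilde\omega^k=\partial\phi^k$.

(iii) Any $n$ sites more than $R_k$ apart all lie in $\cB_k$ with probability at most $R_k^{-1000n}$.

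(iv) For $k\ge1$, the fields $\omega^k,\tilde\omega^k,\phi^k$ equal their predecessors wherever $\varrho_k=0$.

For $k=0$ these hold with $\omega^0$ and $\phi^0$ the representatives of $\partial\theta$ and $\theta-\tilde\theta$ in $[-\frac12,\frac12]$. Moreover $|\phi^0|\le\epsilon$ outside $\cB_0$.

Put $\eta^k=(\omega_1^k,\ \tilde\omega_2^k+\partial_2\phi^k)$, which equals $\omega^k$ outside $\cB_k$. \emph{Given $\delta>0$, choose $\epsilon$ small and then $\ell$ large, independently of $k$. If (i)--(iv) hold up to level $k$, then for $\|f\|_\infty\le R_k^{-7}$,}
\begin{equation}
\log\E\exp\sum f\cdot\eta^k\le\delta\big(\|f\|^2+\|\partial_1f_1\|_1+\|\partial_2f_2\|_1\big).
\label{sg}
\end{equation}
By H\"older's inequality and symmetry it suffices to treat $\omega_1^k$ and $\partial_2\phi^k$, each split into a main part and rare parts. Choose a polynomial $\alpha$ within $\epsilon$ of the gradient of the angle on $m\le|X|\le2/\tau$. Where both segment averages have modulus at least $m$ and $|\nabla X|\le2\epsilon m$, the trapezoid rule gives $|\omega_1^0-O|\le C\epsilon|\nabla X|$. Thus $\omega_1^0$ is $O$, plus an odd term covered by Eq.~(\ref{crude}), plus an odd rare term that is at most $C_\alpha$ and vanishes outside $\cB_0$. A sum over all segments is the average, over the $\ell$ offsets of the cells, of sums with coefficients $\ell f$. Equations~(\ref{crude}) and (\ref{small}) and convexity therefore bound the first two terms as required. The part of $\phi^0$ outside $\cB_0$ contributes at most $\epsilon\|\partial_2f_2\|_1$.

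The rare parts at level $j$ are the remainders just described if $j=0$, and the increments in (iv) if $j\geq1$. With $R=R_j$, they are at most $2R$ and vanish unless $\varrho_j\ge1$. For $i=j,j-1$, color the torus with $CR_i^2$ colors so that sites of one color are more than $R_i$ apart. H\"older's inequality over the colors and (iii) give
\[
\log\E\exp\sum b_z\varrho_j(z)\le CR^{-18}\sum b_z\qquad(0\le b_z\le R^{-4}).
\]
Give level $j$ the H\"older weight $1/R$, and split its rows into at most $5R$ classes with disjoint ranges of dependence. This multiplies $f$ by at most $CR^2$. Equation~(\ref{line}) then leads to $b\le CR^6f_1^2$, and to a contribution $CR^{-12}\|f\|^2$. For $\phi$ we have $b\le CR^2|\partial_2f_2|$ directly, and a contribution $CR^{-16}\|\partial_2f_2\|_1$. The sum over $j$ is small for large $\ell$, which proves Eq.~(\ref{sg}).

To pass to level $k+1$, write $R=R_k$ and $M=R^{1/200000}$, and drop the index $k$ on the fields. Fix a smooth decreasing function $\Psi$ equal to 1 on $(-\infty,0]$ and 0 on $[1,\infty)$. Define
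\[
\chi_{z,\rho}(z')=\Psi\Big(\frac{\log(|z'-z|/\rho)}{\log M}\Big),\qquad \rho=\rho_0M^{2i},\quad 0\le i<10^5 .
\]
The short radii have $\rho_0=R^8$ and the long radii have $\rho_0=R^{14}$. For $z=(x,y)$ and $\chi=\chi_{z,\rho}$, summation by parts gives
\begin{equation}
\sum\chi q=\sum f\cdot\omega,\qquad
\sum_{x'\ge x,\;y'}\chi q=\Delta(z,\rho)+\sum f'\cdot\omega,
\label{stokes}
\end{equation}
where $\Delta(z,\rho)=-\sum_{y'}\chi(x,y')\,\omega_2(x,y')$ depends only on column $x$. Here $f$ is the rotated gradient of $\chi$, and $f'$ is its restriction to the half plane. Both satisfy $\|f\|_\infty\le C/\rho$, $\|f\|^2\le C/\log R$, and $\|\partial_1f_1\|_1+\|\partial_2f_2\|_1\le C$.

We call these fields tests, and say that a test fails if $|\sum f\cdot\eta|>1/100$. We include the tests with the axes exchanged. Apply Eq.~(\ref{sg}) to $10^8\log R$ times a signed sum of tests. For $\delta$ below an absolute constant, $n$ tests with disjoint supports all fail with probability at most $(2R^{-500000})^n$.

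Put $z$ in $\cB_{k+1}$ if the disk of radius $R^{40}$ about it contains the center of a failing test, or 200 points of $\cB_k$ more than $R$ apart. Among $n$ such sites more than $R^{50}$ apart, at least half are bad for the same reason. The probability is thus at most $2^{n+1}\max(R^{200(81-1000)},R^{82-500000})^{n/2}\le R^{-50000n}$, which is (iii).

We need an elementary fact. \emph{Suppose that integer charges are covered by at most 400 disks of radius $R$. Suppose also that $|\sum\chi_{z,\rho}q|<1$ at all disk centers $z$, for all radii of one family. Then the charges split into neutral groups of diameter at most $\rho_0R$, no more numerous than the disks.} There are fewer than $10^5$ distances between centers, so one of the disjoint intervals $[\rho/2,2\rho M]$ contains none. Centers closer than $\rho/2$ then form equivalence classes. A function $\chi_{z,\rho}$ equals 1 on the disks of one class and 0 on all others, so the integer charge of that class is zero.

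The new fields are defined by three rules. In them, an $r$-chain of a set of rows is a maximal subset with consecutive gaps at most $r$.

First, call row $y$ active in column $x$ if $|\Delta((x,y),\rho)|>1/10$ for some long radius. For each $R^{16}$-chain $\cC$ of active rows with diameter at most $R^{17}$, look for an integer measure $\mu$ on the column, with at most 200 atoms, such that
\begin{equation}
\Big|1_{\cC}(y)\,\Delta((x,y),\rho)-\sum\chi_{(x,y),\rho}\,\mu\Big|\le1/5
\quad\text{for all $y$ and all long $\rho$.}
\label{fit}
\end{equation}
By the elementary fact, any two solutions have the same total charge. If one exists and its charge is at most $R^4$ in modulus, add that charge to $\omega_2$ at the first row of $\cC$. Call the total addition $n(x,y)$.

Second, the curl is now $q^*=q+\partial_1n$. Take each neutral $R^{18}$-chain of the support of $q^*(x,\cdot)$ with diameter at most $R^{19}$. Add to $\omega_1(x,\cdot)$ the function that vanishes outside the span of the chain and whose vertical difference is $q^*$ on that span. These two rules define $\omega^{k+1}$.

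Third, let $z'$ be the first site at or to the left of $z$ that is farther than $R^{21}$ from $\cB_k$. If $|z-z'|\le R^{22}$, let $\phi^{k+1}(z)$ be $\phi^k(z')$ plus the sum of $\omega_1^{k+1}-\tilde\omega_1^{k+1}$ from $z'$ to $z$. Otherwise leave $\phi$ unchanged.

The corrections to $\omega$ are integers of modulus at most $R^{24}$ and range at most $R^{20}$, and $|\phi^{k+1}|\le R^{47}$. Since $n$ depends on one column and $q^*$ is odd, (i) holds.

To check (ii) and (iv), take $z\notin\cB_{k+1}$. The points of $\cB_k$ within $R^{40}$ of $z$ are covered by 200 disks of radius $R$. So some annulus about $z$, of width $R^{30}$ and inner radius between $R^{30}$ and $R^{32}$, contains none. All tests and rules have much shorter range. We may therefore work inside the middle circle of this annulus and disregard everything beyond the annulus. There $\sum|q|\le R^4$ and $\sum|\omega-\eta|\le R^4$, and no test fails. Hence $|\sum f\cdot\omega|\le1/90$ for every test.

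By the first identity in Eq.~(\ref{stokes}), $q$ splits into at most 200 neutral groups of diameter at most $R^9$. Choose a row in each group. Let $\mu_x$ be the measure on column $x$ that puts at this row the charge of the group in $x'\ge x$. This charge vanishes unless the group straddles the column. For a long radius, $\chi$ varies by at most $CR^{-5}$ across a group, so the second identity gives
\[
\Big|\Delta((x,y),\rho)-\sum\chi_{(x,y),\rho}\,\mu_x\Big|\le1/50 .
\]

Split the atoms of $\mu_x$ into $2R^{15}$-chains, which we call clusters. The functions $\chi$ centered at one row see at most one cluster. Every active row sees a cluster, and the active rows that see a given cluster lie in one chain $\cC$. Each $\cC$ thus has diameter at most $R^{17}$. The sum of the clusters seen from $\cC$ solves Eq.~(\ref{fit}), with error at most $1/10+1/50$. A cluster seen by no active row is neutral, by the elementary fact. It follows that $n(x,\cdot)-\mu_x$ is a sum of at most 200 neutral pieces, each of diameter at most $2R^{17}$.

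The same is true of $q(x,\cdot)+\mu_{x+1}-\mu_x$, group by group. So $q^*(x,\cdot)$ is a sum of at most 600 such pieces. Merging pieces whose spans overlap gives neutral pieces of diameter below $R^{18}$. Every $R^{18}$-chain is therefore neutral and has diameter at most $R^{19}$. The second rule then removes the curl entirely, and $\omega$ changes only within $R^{20}$ of $\cB_k$. The same holds for $\tilde\omega$.

Consequently $\omega^{k+1}-\tilde\omega^{k+1}$ is the gradient of a function in our disk. Enclose the $R^{20}$-neighborhood of $\cB_k$ in non-touching rectangles of side at most $R^{21}/2$, by merging any that touch. On their connected complement this function is $\phi^k$ plus a constant. For $z$ and its neighbors, the site $z'$ of the third rule lies within $R^{22}$ and in this complement. Thus $\phi^{k+1}$ has the required gradient at $z$. This proves (ii) and (iv) and completes the induction.

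The fifth step bounds the winding number. Let $k$ be the last level, so that $R_k^8\le L<R_k^{400}$. By (iii), $\cB_k$ is empty except with probability $R_k^{-200}$. If $\sum_y\omega_2^k(x,y)=0$, there is a real function $h$ on column $x$ with $h\equiv\theta$ modulo 1 and $\partial_2h=\omega_2^k$. It is unique up to an integer. Set
\[
F_x=\exp\Big(\frac{2\pi i}L\sum_yh(x,y)\Big),
\]
and set $F_x=0$ if there is no such $h$. This is a function of column $x$ alone, and it is multiplied by $e^{i\vartheta}$ when all $\xi$ are rotated by $\vartheta$.

Let $P=L^{-1}\sum\eta_2^k$ and $P'=L^{-1}\sum_{0\le x<L/2,\;y}\eta_1^k$. When $\cB_k$ is empty, $\omega^k=\eta^k$ has no curl, and the integer $\sum_y\omega_2^k(x,y)$ equals $P$ for every $x$. If also $P=0$, then $F_{L/2}\bar F_0=e^{2\pi iP'}$. Take $R_0\ge\delta^{-1/2}$. Equation~(\ref{sg}) with coefficients $\pm\delta^{-1/2}/L$ gives $\E|P|+\E|P'|\le C\sqrt\delta$. For any given integer $n\geq1$, we can therefore choose $\delta$, $\epsilon$, and $\ell$ so that
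\begin{equation}
\frac12\le\big|\E\,\bar F_0^nF_{L/2}^n\big|
=Z^{-1}\Big|{\rm Tr}\,\cT[\sE\bar F^n]\,\cT^{L/2-1}\,\cT[\sE F^n]\,\cT^{L/2-1}\Big| .
\label{rigid}
\end{equation}

Twisting a line by $\vartheta$ weights the world lines by $e^{i\vartheta W}$, and acts on the Fock space as a rotation. Thus $W$ is represented by the generator of rotations. It commutes with $\cT$ and is shifted by $\pm n$ by $\cT[\sE F^n]$. Let $\Pi$ project onto $|W|\ge n/2$, so that ${\rm Tr}\,\Pi\cT^L=Z\,{\rm Prob}(|W|\ge n/2)$. Insert $\Pi+(1-\Pi)$ next to the first power of $\cT$ in Eq.~(\ref{rigid}). In the term with $1-\Pi$, the shift allows us to insert $\Pi$ next to the second power. Also
\[
{\rm Tr}\big(\cT[\sE F^n]^\dagger\,\cT[\sE F^n]\big)^{L/2}=Z\,\E\prod_{x\ {\rm even}}\bar F_x^nF_{x+1}^n\le Z .
\]
H\"older's inequality now gives $1/2\le2\,{\rm Prob}(|W|\ge n/2)^{1/2-1/L}$. The probability is therefore at least $1/64$, and $\langle W^2\rangle\ge n^2/256$ for all $\beta\ge\ell^3$. Since $n$ was arbitrary, Eq.~(\ref{main}) is proved.

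For Eq.~(\ref{power}) we use Ref.~\cite{hlru}, Corollary 2.8 with Theorems 2.4, 2.6, and 2.9. They give the following alternative at each temperature. Either $\langle\sigma_0^1\sigma_z^1(u)\rangle$ decays exponentially in $|z|$, uniformly in $u$ and in large tori, or every limit of torus states obeys Eq.~(\ref{power}). It remains to exclude the first case.

Twist two opposite lines by $\vartheta$ and $\vartheta'$. The partition function depends only on $\vartheta+\vartheta'$, so $\langle W^2\rangle=-Z^{-1}\partial_\vartheta\partial_{\vartheta'}Z$ at zero twist. This is a double time integral of $4L^2$ terms $\pm\langle K_1K_2\rangle$, where $K_a$ is a product of two spins $\sigma^a$, one at each line. We have $|\langle K_1K_2\rangle|\le\langle K_1\rangle\langle K_2\rangle$ by Ginibre's argument \cite{ginibre}. Namely, in two copies of the system write $K^\pm=K\otimes1\pm1\otimes K$. The operators $(\sigma^1)^\pm$ and $\pm(\sigma^2)^\pm$ have nonnegative entries in a Bell basis. So does minus the doubled Hamiltonian, and hence $\pm\langle K_1^\pm K_2^\pm\rangle\ge0$. It follows that
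\[
\langle W^2\rangle\le4\beta^2L^2\max_{u,\;|z|\ge L/2-1}\langle\sigma_0^1\sigma_z^1(u)\rangle^2 .
\]
Exponential decay would force $\langle W^2\rangle\to0$, contrary to Eq.~(\ref{main}). This proves Eq.~(\ref{power}).

These bounds may be compared with the simulations. At high temperature the standard cluster expansion gives exponential decay, and the last inequality gives $n_s\to0$. At low temperature, Eq.~(\ref{power}) and the known upper bounds \cite{kt} place the density matrix between two powers of the distance. Equation~(\ref{main}) with $A>2/\pi$ puts $n_s$ above the universal-jump line $2k_{\rm B}T/\pi t$, as the data of Ref.~\cite{om} suggest. Our $T_A$ is, however, far below the measured $T_{\rm KT}\simeq0.343\,t/k_{\rm B}$ \cite{hk}. We have not proved that the transition temperature is unique, nor derived the universal jump or the critical exponents. The proof relies on reflection positivity, and it does not cover other fillings, fixed particle number, or random potentials.

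In summary, the two-dimensional hard-core Bose gas at mean density $1/2$ has a nonzero superfluid density and algebraic correlations at all sufficiently low positive temperatures, and has neither at high temperature. The main tool is the nonlinear Gaussian bound (\ref{line}), which keeps the screening by bound vortices small on every scale.

\begin{thebibliography}{99}
\bibitem{bkt} V. L. Berezinskii, Sov. Phys. JETP {\bf 32}, 493 (1971); J. M. Kosterlitz and D. J. Thouless, J. Phys. C {\bf 6}, 1181 (1973).
\bibitem{loh} E. Loh, D. J. Scalapino, and P. M. Grant, Phys. Rev. B {\bf 31}, 4712 (1985).
\bibitem{om} T. Onogi and Y. Murayama, arXiv:cond-mat/9306016.
\bibitem{hk} K. Harada and N. Kawashima, arXiv:cond-mat/9803090; R. G. Melko, A. W. Sandvik, and D. J. Scalapino, arXiv:cond-mat/0302591.
\bibitem{fs} J. Fr\"ohlich and T. Spencer, Commun. Math. Phys. {\bf 81}, 527 (1981).
\bibitem{vel} D. van Engelenburg and M. Lis, Commun. Math. Phys. {\bf 399}, 85 (2023); M. Aizenman, M. Harel, R. Peled, and J. Shapiro, arXiv:2110.09498.
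\bibitem{oai} OpenAI, \emph{The critical correlation exponent of the planar XY model}, preprint (2026), github.com/openai/math.
\bibitem{spw} P. Stachura, W. Pusz, and J. Wojtkiewicz, arXiv:1908.09188, Sec. 6.
\bibitem{dls} F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. {\bf 18}, 335 (1978).
\bibitem{kls} T. Kennedy, E. H. Lieb, and B. S. Shastry, Phys. Rev. Lett. {\bf 61}, 2582 (1988); see also K. Kubo and T. Kishi, \emph{ibid.} {\bf 61}, 2585 (1988).
\bibitem{kt} T. Koma and H. Tasaki, Phys. Rev. Lett. {\bf 68}, 3248 (1992); C. Benassi, J. Fr\"ohlich, and D. Ueltschi, Ann. Henri Poincar\'e {\bf 18}, 2831 (2017).
\bibitem{ptr} A. Paramekanti, N. Trivedi, and M. Randeria, arXiv:cond-mat/9801053.
\bibitem{hlru} L. Heeney, M. Lis, K. Ryan, and D. Ueltschi, \emph{Geometric correlation inequalities for the quantum XY and dimer models}, arXiv:2612.37706.
\bibitem{pc} E. L. Pollock and D. M. Ceperley, Phys. Rev. B {\bf 36}, 8343 (1987).
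\bibitem{fss} J. Fr\"ohlich, B. Simon, and T. Spencer, Commun. Math. Phys. {\bf 50}, 79 (1976).
\bibitem{bhatia} R. Bhatia, \emph{Matrix Analysis} (Springer, New York, 1997), Theorem IX.3.1.
\bibitem{kp} R. Koteck\'y and D. Preiss, Commun. Math. Phys. {\bf 103}, 491 (1986). The partition function is nonzero if, for every site, the sum of $|\text{activity}|\,e^{\text{number of sites}}$ over the polymers containing it is at most 1.
\bibitem{blmt} A. Bakshi, A. Liu, A. Moitra, and E. Tang, arXiv:2403.16850.
\bibitem{fl} J. Fr\"ohlich and E. H. Lieb, Commun. Math. Phys. {\bf 60}, 233 (1978).
\bibitem{gacs} P. G\'acs, J. Comput. Syst. Sci. {\bf 32}, 15 (1986); S. Bravyi and J. Haah, Phys. Rev. Lett. {\bf 111}, 200501 (2013).
\bibitem{gs} C. Garban and A. Sep\'ulveda, arXiv:2002.12284.
\bibitem{ginibre} J. Ginibre, Commun. Math. Phys. {\bf 16}, 310 (1970); C. Benassi, B. Lees, and D. Ueltschi, J. Stat. Phys. {\bf 164}, 1157 (2016).
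\end{thebibliography}
\end{document}
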